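\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\kF}{\mathcal F}
\newcommand{\kD}{\mathcal D}
\newcommand{\kM}{\mathcal M}
\newcommand{\HH}{\mathbf H}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf The true self-avoiding walk in dimension four and higher:
transience and diffusivity at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
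We consider the ``true'' self-avoiding walk of Amit, Parisi and Peliti on
$\Z^d$, started with no local time. For $d\ge4$ and weak repulsion, we prove
that the walk is transient and that it converges to Brownian motion under
diffusive scaling, with a polynomial rate. The proof cuts the trajectory into
strands, compares each strand with a copy that has no past, and rules out
folding by a capacity estimate.
\newline
MSC 2020 \emph{subject classifications.} Primary 60K35; 60F17; 82B41.
\end{abstract}

\section{Introduction}
This paper is about a walk on $\Z^d$ which is pushed away from the sites it has
visited most. Fix $\beta\ge0$, let $X_0=0$, and let $\ell_n(x)$ be the number of
$m\le n$ with $X_m=x$. For each neighbor $y$ of $X_n$, set
\begin{equation}\label{rule}
\pp[X_{n+1}=y\mid X_0,\dots,X_n]
=\frac{e^{-\beta\ell_n(y)}}{\sum_{y'\sim X_n}e^{-\beta\ell_n(y')}}.
\end{equation}
This is the \emph{true}, or \emph{myopic}, self-avoiding walk, introduced in
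1983 by Amit, Parisi and Peliti \cite{APP}. They predicted that it is diffusive
in every dimension above two. We prove this when $d\ge4$ and $\beta$ is small.
We first recall what is known.

\paragraph{The true self-avoiding walk.}
The renormalization arguments of \cite{APP,OP} single out $d=2$ as the critical
dimension. In dimension one, T\'oth \cite{T} proved limit theorems on the scale
$n^{2/3}$ for the walk repelled by edges, and T\'oth and Werner \cite{TW}
constructed the limiting process. In dimension two, T\'oth and Valk\'o \cite{TV}
obtained superdiffusive bounds for a continuous analogue.

For $d\ge3$ the main result is due to Horv\'ath, T\'oth and Vet\H o \cite{HTV}.
They study a continuous time variant, started from a \emph{random} initial
profile which makes the environment seen from the walker stationary. They prove
diffusive bounds, and a central limit theorem for a class of jump rates.
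Stationarity is essential to their method, which does not reach the walk started
with no local time. To our knowledge, neither transience nor diffusivity of
\eqref{rule} had been proved for any $\beta>0$.

\paragraph{Self-interacting walks in high dimension.}
Elboim and Sly \cite{ES} devised an induction on scales for the cyclic walk of
the interchange process in $d\ge5$. Elboim and Kozma \cite{EK} used this scheme
to prove that the weakly once-reinforced walk is transient and diffusive in
$d\ge6$. For the Lorentz mirror walk, Elboim, Gloria and Hern\'andez \cite{EGH}
reach $d=4$, but only up to a large finite time.

Two obstacles separate our problem from these works. First, the interaction in
\eqref{rule} is unbounded and never saturates, whereas \cite{EK} leaves a trap
by using that a box can only be modified finitely many times. Second, in
dimension four a walk meets its past at infinitely many scales, so it cannot be
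coupled once and for all with a walk that ignores this past.

\paragraph{Folding and capacity.}
Our guide is the study by Asselah and Schapira \cite{AS} of downward deviations
for the range of simple random walk. They slice the trajectory into strands, and
bound the interaction of a strand with the past by the Green potential of the
past range, seen from the walker. This potential can be large only if the walk
\emph{folds}, that is, visits many balls many times. The cost of folding is then
measured by the capacity of the union of these balls. We follow the same three
steps, for a walk whose law is not known in advance and has to be controlled
along the way.

\paragraph{Results.}
Let $W$ be a standard Brownian motion in $\R^d$.

\begin{theorem}\label{theo-clt}
Assume that $d\ge4$. There exist $\beta_0>0$ and $c>0$ such that for every
$\beta\in[0,\beta_0]$ there is $\sigma=\sigma(\beta)>0$ with the following
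property. For all $n$ large enough, $X$ and $W$ can be coupled so that
\begin{equation}\label{main}
\pp\Big[\max_{m\le n}|X_m-\sigma W_m|>n^{1/2-c}\Big]\le\exp\big(-c(\log n)^2\big).
\end{equation}
In particular $(X_{\lfloor nu\rfloor}/\sqrt n)_{u\ge0}$ converges in law to
$\sigma W$. Moreover $\sigma(\beta)^2\to1/d$ as $\beta\to0$.
\end{theorem}

\begin{theorem}\label{theo-trans}
Assume that $d\ge4$ and $\beta\le\beta_0$. Then the walk is transient. More
precisely, $|X_n|=n^{1/2+o(1)}$ almost surely, and
$\E[|X_n|^2]=d\sigma^2n+O(n^{1-c})$.
\end{theorem}

\begin{remark}
We do not treat $d=3$, nor large $\beta$. The assumption $d\ge4$ is needed in
Section~\ref{sec-memory}, and the smallness of $\beta$ only serves to start the
induction.
\end{remark}

\begin{remark}
We use three properties of the weight $j\mapsto e^{-\beta j}$: it is positive,
nonincreasing, and nearly constant on a long initial interval. The proof applies
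to any weight with these properties.
\end{remark}

The main technical step is to show that the walk does not fold. The full
statement is Proposition~\ref{prop-reg}. Here is its simplest consequence.

\begin{proposition}\label{prop-fold}
Assume that $d\ge4$ and $\beta\le\beta_0$. For $n$ large enough, with
probability at least $1-\exp(-c(\log n)^2)$, the time spent up to time $n$ in
any ball of radius $L\ge1$ is at most $n^{1/100}L^2$.
\end{proposition}

\paragraph{Sketch of our approach.}
We argue by induction on a length scale $r$. The hypothesis is roughly as
follows. As long as a ball of radius $2r$ has been crossed at most $r^\theta$
times, the walk near this ball exits spheres almost uniformly, and stays close
to a copy of itself that has no past. We require this whatever the walk does far
from the ball, which makes distant balls effectively independent. This adversary
is the ``demon'' of \cite{EK}, and the comparison with copies comes from
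\cite{ES}. Exit laws were used as an induction hypothesis by Bolthausen and
Zeitouni \cite{BZ}, for walks in random environment.

We first show that the walk does not fold. The number of crossings of a small
ball, truncated at $r^\theta$, is an almost superharmonic function of the
center. So if many small balls were crossed too often, their capacity would
force too many crossings of a large ball. Thus the bound on crossings passes
from each scale to a smaller one. At a very small scale the trajectory is
sparse, and an energy estimate converts crossings into time.

We then show that the walk forgets its past. The walk and its copy disagree
again and again, but each time they have a good chance to stop doing so until
they next meet the distant past. These meetings are counted by the Green
potential of \cite{AS}. Hence few strands carry a disagreement, and this
restores the hypothesis at the next scale.

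Section~\ref{sec-prel} sets up the induction and collects the tools.
Section~\ref{sec-cap} contains the capacity argument, and
Section~\ref{sec-slice} turns it into bounds on occupation times. The loss of
memory is proved in Section~\ref{sec-memory}, and the theorems in
Section~\ref{sec-proof}.

\section{Preliminaries}\label{sec-prel}
\subsection{Notation}
Throughout, $d\ge4$. We write $|\cdot|$ for the Euclidean norm and for
cardinality, and $B(x,r)$ for the closed ball in $\R^d$. The mean of $f$ on the
unit sphere centered at $x$ is $\Pi f(x)$. For $f$ of class $C^2$, the difference
$\Pi f(x)-f(x)$ is a weighted average of $\Delta f/(2d)$ over $B(x,1)$. The
\emph{diameter} of a time interval is that of the set of sites visited during
it. A \emph{dyadic} number is a power of two. We fix
\[
\kappa=\frac1{100d},\qquad \gamma=\frac\kappa{10},\qquad K=40000,\qquad
a=\frac\kappa{10K}.
\]
We then choose $\eta>0$ small enough given $a$, next $\eps,\theta>0$ small enough
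given $\eta$, and we set $\alpha=\theta/(30d)$.

The constants $c,C$ depend only on $d$, and never on $\beta$. Those which appear
as exponents do not depend on the choice of $\eta,\eps,\theta$. The letter $R$
denotes a large integer, and $Q=R^\eta$. An event holds \emph{with overwhelming
probability} (w.o.p.) if it fails with probability at most
$\exp(-c(\log R)^2)$, uniformly in $\beta$ and in the walk considered. We freely
intersect polynomially many such events.

\subsection{Walks with an adversary}
Order the $2d$ unit vectors, and cut $[0,1]$ into consecutive intervals whose
lengths are the probabilities in \eqref{rule}. This realizes the dynamics as
\begin{equation}\label{update}
X_{n+1}=X_n+\Phi\big((\ell_n(X_n+e))_{|e|=1},\,U_{n+1}\big),
\end{equation}
where the \emph{noise} $(U_n)$ is i.i.d.\ and uniform on $[0,1]$.

\begin{definition}
Let $\Lambda\subset\R^d$. A \emph{$\Lambda$-walk} is a process $(X_n,U_n)$ in
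$\Z^d\times[0,1]$, adapted to some filtration $(\kF_n)$, where $X$ is a nearest
neighbor path with arbitrary starting point. We only require that on
$\{X_n\in\Lambda\}$, the variable $U_{n+1}$ is uniform given $\kF_n$ and
\eqref{update} holds.
\end{definition}

A $\Lambda$-walk is a $\Lambda'$-walk for all $\Lambda'\subset\Lambda$. Call an
event \emph{finitary} if it is an increasing union of events $F^{(n)}$, where
$F^{(n)}$ is determined by $X_0,\dots,X_n$ and by the restrictions of the maps
$\Phi(\cdot,U_m)$, $m\le n$, to $\{0,\dots,n\}^{2d}$. The next lemma is a version
of the product bound of \cite{EK}.

\begin{lemma}\label{lem-product}
Let $\Lambda_1,\dots,\Lambda_k$ be disjoint, and let $F_1,\dots,F_k$ be finitary
events. Assume that $\pp[F_i]\le p$ for every $\Lambda_i$-walk. Then
$\pp[F_1\cap\dots\cap F_k]\le p^k$ for every $(\bigcup_i\Lambda_i)$-walk.
\end{lemma}
\begin{proof}
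We may replace $F_i$ by $F_i^{(n)}$, so that only finitely many values of the
noise need to be distinguished. Define $V_i$ on histories by backward induction,
starting from $V_i=\ind_{F_i}$ at time $n$. If the current position is in
$\Lambda_i$, average over the next noise variable. Otherwise, maximize over the
next position and noise. The maximizing choices define a $\Lambda_i$-walk, so
$V_i\le p$ at time $0$. At each step of a $(\bigcup_i\Lambda_i)$-walk, at most
one of the $V_i$ is averaged, and the others cannot increase. Thus $\prod_iV_i$
is a supermartingale.
\end{proof}

\subsection{Steps, windows, and the induction hypothesis}
Let $r\ge1$ be an integer. Set $\tau_0=0$ and
$\tau_{j+1}=\inf\{n>\tau_j:|X_n-X_{\tau_j}|\ge r\}$. We call
$[\tau_j,\tau_{j+1}]$ an \emph{$r$-step}. The \emph{load} of $x\in\R^d$ is
\[
N_r(x,n)=|\{j:\ \tau_j\le n,\ X_{\tau_j}\in B(x,2r)\}|.
\]
From any initial local times, the dynamics \eqref{rule} leaves every finite set.
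Indeed, a neighbor of a site visited infinitely often cannot keep a bounded
local time. So $X_{\tau_j}$ and $\ell_{\tau_j}$ determine, through \eqref{rule},
a law $\mu_j$ for $(X_{\tau_{j+1}}-X_{\tau_j})/r$. The step is \emph{good} if
\[
\Big|\int f\,d\mu_j-\Pi f(0)\Big|\le r^{-\gamma}\qquad
\text{for every $1$-Lipschitz $f$.}
\]
This is known at time $\tau_j$. For a $\Lambda$-walk with
$B(X_{\tau_j},r)\subset\Lambda$, the law $\mu_j$ is the true conditional law.

For $s\ge0$, the \emph{fresh copy} $Y^s$ is the solution of \eqref{update}
started from the origin with no past, and driven by $U_{s+1},U_{s+2},\dots$.
A \emph{disagreement} between two walks driven by the same noise is a time step
at which their increments differ. For dyadic $t$, a \emph{$t$-window} is an
interval $[s,s+t]$ with $s\in t\N$. It is \emph{good} if
\begin{enumerate}
\item[(W1)] $|X_{s+u}-X_s-Y^s_u|\le t^{2/5}$ for all $u\le t$;
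\item[(W2)] for each dyadic $g\le t^{1-2a}$, at most one third of the $g$-windows
in $[s,s+t]$ contain a disagreement between $X$ and $Y^s$.
\end{enumerate}

Let $t(r)$ be the largest dyadic number not exceeding $r^{2-4\eta}$. Every large
dyadic number is of this form. A point $x$ is \emph{$r$-defective} if, at some
time $n$ with $X_n\in B(x,6r)$ and $N_r(x,n)\le r^\theta$, the walk starts an
$r$-step or a $t(r)$-window which is not good. This is a finitary event. Our
induction hypothesis is
\begin{equation*}
\HH(r):\qquad \pp[x\text{ is $r$-defective}]\le r^{-1/10}\quad
\text{for all $x\in\R^d$ and all $B(x,20r)$-walks.}
\end{equation*}
Note that the control holds on a larger ball than the one in which the load is
counted. This will matter in Section~\ref{sec-cap}.

We call \emph{net points} at scale $r$ the points of $(r/d)\Z^d$.

\begin{lemma}\label{lem-defect}
Assume $\HH(r)$, with $R^{\eps/2}\le r\le R$. Let $E$ be a set of at most
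$r^{1/20}$ net points. For any $\bigcup_{x\in E}B(x,20r)$-walk, w.o.p.\ at most
$C\log r$ points of $E$ are $r$-defective.
\end{lemma}
\begin{proof}
Otherwise there are $k=\lceil\log r\rceil$ defective points whose balls of radius
$20r$ are disjoint. By Lemma~\ref{lem-product} and a union bound, this has
probability at most $(r^{1/20}r^{-1/10})^k$.
\end{proof}

Finally, for the walk \eqref{rule} we set $\sigma_t^2=\E[|X_t|^2]/(dt)$. By
lattice symmetry, $X_t$ is centered with covariance $t\sigma_t^2I$.

\subsection{On local times}
The next lemma says that a sparse trajectory cannot have large local times. It
holds for every $\beta\ge0$.

\begin{lemma}\label{lem-energy}
Let $\rho\in[R^\eps,R]$ and $x_0\in\Z^d$, and let $X$ be a
$B(x_0,\rho^{d+6})$-walk. W.o.p., we have $\ell_n(x_0)\le\rho^C$ at every time
$n$ at which each ball of radius $\rho$ centered in $B(x_0,\rho^{d+5})$ contains
an unvisited site.
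\end{lemma}
\begin{proof}
We begin with a crude bound. From a site $y$, the walk jumps to a neighbor of
minimal local time with conditional probability at least $1/(2d)$. So w.o.p.,
for all $y\in B(x_0,\rho^{d+6})$ and $m\ge\rho/2$, at least $m/(4d)$ of the first
$m$ jumps from $y$ are of this kind. If $y'\sim y$, there are at most
$2d(\ell_n(y')+1)$ such jumps before time $n$. Hence
$\ell_n(y)\le8d^2\ell_n(y')+\rho$. Following a path to an unvisited site, we get
$\ell_n\le e^{C\rho}$ on $B(x_0,\rho^{d+5})$.

Let $L=\rho^{d+2}$ and $\chi(x)=(e^{-|x-x_0|/L}-e^{-\rho^2})_+$. For $x\sim y$
we have $|\chi(x)-\chi(y)|\le2(\chi(x)+e^{-\rho^2})/L$. By the crude bound, the
terms carrying a factor $e^{-\rho^2}$ contribute at most $1$ to each sum below.
Write $\ell=\ell_n$, $\chi_{xy}=\max(\chi(x),\chi(y))$, and
\[
\Sigma=\sum_x\chi(x)\ell(x)^2,\qquad
\mathcal E=\sum_{\{x,y\}:\,x\sim y}\chi_{xy}\big(\ell(x)-\ell(y)\big)^2.
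\]
Since the weights in \eqref{rule} decrease with the local time, the conditional
mean of $\ell_m(X_{m+1})$ is at most the mean of $\ell_m$ over the neighbors of
$X_m$. Therefore
\begin{equation}\label{cheb}
\sum_{m<n}\chi(X_m)\ell_m(X_{m+1})\le
\frac1{2d}\sum_{m<n}\chi(X_m)\sum_{y\sim X_m}\ell_m(y)+\kM_n,
\end{equation}
where $\kM$ is a martingale whose $m$-th increment lies in a predictable interval
of length $b_m=\chi(X_m)\max_{y\sim X_m}\ell_m(y)$.

At the successive visits to a site, $\ell_m(X_{m+1})$ takes the values
$0,1,2,\dots$. So the left side of \eqref{cheb} is at least
$\frac12\Sigma-\frac12\sum\chi\ell-C\Sigma/L-1$. On the right side, each pair
made of a visit to $x$ and a visit to a neighbor $y$ is counted at most once. So
the double sum, divided by $2d$, is at most
\[
\frac1{2d}\sum_{\{x,y\}:\,x\sim y}\chi_{xy}\ell(x)\ell(y)
\le\frac12\Sigma-\frac{\mathcal E}{4d}+\frac{C\Sigma}L+1.
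\]
It follows that $\mathcal E\le C(\Sigma/L+\sum\chi\ell+|\kM_n|+1)$.

Each site in the support of $\chi$ is joined to an unvisited site by a path of
length at most $C\rho$, and an edge belongs to at most $C\rho^d$ of these paths.
The Cauchy--Schwarz inequality gives $\Sigma\le C\rho^{d+1}\mathcal E+1$. By our
choice of $L$,
\begin{equation}\label{absorb}
\Sigma\le C\rho^{d+1}\Big(\sum\chi\ell+|\kM_n|+1\Big).
\end{equation}
Now $\sum\chi\ell\le CL^{d/2}\sqrt\Sigma$. Also $\chi\ell\le\sqrt\Sigma$
pointwise, so that
\[
V_n:=\sum_{m<n}b_m^2\le\sum_x\chi(x)^2\ell(x)\sum_{y\sim x}\ell(y)^2
\le C(1+\Sigma)^{3/2}.
\]
By Azuma's inequality, applied on each dyadic range of $1+V_n$, w.o.p.\
$|\kM_n|\le\rho(1+V_n)^{3/5}$ for all $n$. Hence
$|\kM_n|\le C\rho(1+\Sigma)^{9/10}$, and \eqref{absorb} yields
$\Sigma\le\rho^C$.
\end{proof}

\subsection{On Brownian motion}
We use the following consequence of Zaitsev's version of the
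Koml\'os--Major--Tusn\'ady theorem \cite{Z}. Let $\xi_1,\dots,\xi_n$, with
$n\ge2$, be i.i.d.\ centered vectors in $\R^d$, with identity covariance and
$|\xi_i|\le b$. Then they can be coupled with $W$ so that for all $x\ge0$,
\begin{equation}\label{KMT}
\pp\Big[\max_{j\le n}|\xi_1+\dots+\xi_j-W_j|>Cb(x+\log n)\Big]\le e^{-x}.
\end{equation}

The next lemma is a quenched form of the fact that Brownian paths in dimension
four barely miss each other (see \cite{L} for such estimates).

\begin{lemma}\label{lem-miss}
Let $W,W'$ be independent Brownian motions started from the origin. For $\lambda$
large enough, with probability at least $1-\lambda^{-6}$,
\[
\pp\big[\operatorname{dist}(W[\lambda^{-4},1],W'[0,\infty))\le\lambda^{1-K}
\,\big|\,W\big]\le1/3.
\]
\end{lemma}
\begin{proof}
By projection we may assume that $d=4$. Let $g=\lambda^{-4}$,
$\delta=\lambda^{1-K}$ and $q(x)=\delta^2+|x|^2$. The function $1/q$ is
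superharmonic, and hence so is
\[
\psi(y)=\int_{g/2}^1\frac{du}{q(y-W_u)}.
\]
The conditional probability is thus at most $\psi(0)/\inf\psi$, where the infimum
is over the $\delta$-neighborhood of $W[g,1]$.

For a Brownian motion $\widetilde W$ started anywhere, let
$A_u=\int_0^udv/q(\widetilde W_v)$. We have $2/q\le\frac12\Delta\log q\le4/q$ and
$|\nabla\log q|^2\le4/q$. By It\^o's formula and the exponential martingale
inequality, for any $b,x>0$, with probability at least $1-2e^{-bx}$,
\begin{equation}\label{ito}
(2-2b)A_u-x\le\log\frac{q(\widetilde W_u)}{q(\widetilde W_0)}\le(4+2b)A_u+x
\qquad\text{for all }u\ge0.
\end{equation}
Apply this to $W_{g/2+\cdot}$, with $b=1/2$ and $x=20\log\lambda$. Except with
probability $C\lambda^{-8}$, we have $|W_{g/2}|\ge\lambda^{-4}$ and
$q(W_1)\le\lambda$, and therefore $\psi(0)\le30\log\lambda$.

Next, for $v\in[g,1]\cap\delta^3\N$, apply \eqref{ito} to
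$\widetilde W_u=W_{v-u}-W_v$, with $b=10$ and $x=\frac12\log(1/\delta)$. Except
with probability $e^{-cg/\delta}$, the function $q(\widetilde W_u)$ reaches
$\delta$ before time $g/2$. So $A_{g/2}\ge\frac1{48}\log(1/\delta)$ for all these
$v$, except with probability $C\delta^2$. We may also assume that $W$ moves by at
most $\delta$ in any time $\delta^3$. If $|y-W_v|\le2\delta$, then
$q(y-W_u)\le9q(W_u-W_v)$. Hence
$\inf\psi\ge\frac1{432}\log(1/\delta)\ge90\log\lambda$.
\end{proof}

\section{Bound on the load}\label{sec-cap}
Until Section~\ref{sec-base}, we write $T=t(R)$ and we assume that
\begin{equation}\label{IH}
\begin{gathered}
\HH(r)\text{ holds for all integers }r\in[R^{\eps/2},R),\\
\tfrac12\le\sqrt d\,\sigma_t\le2\ \text{ for all dyadic }t<T.
\end{gathered}
\end{equation}
We fix $z\in\R^d$ and a $B(z,20R)$-walk $X$, and we let
\[
\zeta=\inf\{n:\ N_R(z,n)>2R^\theta\}.
\]
The result of this section is that a bound on the load at scale $R$ implies one
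at smaller scales.

\begin{proposition}\label{prop-load}
W.o.p., for all integers $\rho\in[R^\eps,R^{1-\alpha}]$, all $x\in B(z,12R)$ and
all $n<\zeta$, we have $N_\rho(x,n)\le\rho^\theta$.
\end{proposition}

It is enough to treat a fixed $\rho\in[R^{1-2\alpha},R^{1-\alpha}]$, using only
$\HH(r)$ for $r=\lfloor R^{1-3\alpha}\rfloor$. Indeed, a smaller $\rho$ is then
reached by downward induction: we apply this case with
$\lceil\rho^{1/(1-\alpha)}\rceil$ in place of $R$, and with each lattice point of
$B(z,12R)$ in place of $z$.

We take $z$ as the origin and $r$ as the unit of length. Let $Z_j$ be the
starting point of the $j$-th $r$-step, so that $1\le|Z_{j+1}-Z_j|\le1+1/r$. Set
\[
M=R/r,\qquad k=r^\theta,\qquad J=M^{1/10}.
\]
Our choice of parameters gives $M^d\le k^{1/4}$ and $k^2\le r^\gamma$. We only
consider net points in $B(0,18M)$, and $\kD$ denotes the set of those which are
$r$-defective. By Lemma~\ref{lem-defect}, we may assume that $|\kD|\le C\log r$.

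\subsection{Regular steps}
A net point $x$ is \emph{saturated} at index $j$ if more than $k$ of
$Z_0,\dots,Z_j$ lie in $B(x,2)$. It is \emph{active} at index $j$ if it is not
saturated, and all steps of index at most $j$ started in $B(x,6)$ are good. A
point outside $\kD$ is active until it is saturated. Step $j$ is \emph{regular}
if $Z_j$ is within distance $6$ of a point which is active at index $j$. A
regular step is good, and its regularity is known when it starts.

A good step started in $B(x,6)\setminus B(x,2)$ gets closer to $x$ by $1/2$ with
probability at least $c$. Suppose that $Z_j\in B(x,6)$ and that $x$ is active.
Then with conditional probability at least $c$, within ten steps, either $Z$
enters $B(x,2)$ or $x$ stops being active. Since $x$ is saturated after $k+1$
visits to $B(x,2)$, w.o.p.
\begin{equation}\label{few}
\text{at most $Ck$ regular steps start in any given unit ball.}
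\end{equation}
So there are at most $CkM^d$ regular steps in all. Let $(f_j)$ be a predictable
sequence of functions, with $f_j$ $1$-Lipschitz on $B(Z_j,2)$. By the definition
of good steps and Azuma's inequality, w.o.p.\ for all $n$,
\begin{equation}\label{azuma}
\Big|\sum_{j<n,\ j\text{ regular}}\big(f_j(Z_{j+1})-\Pi f_j(Z_j)\big)\Big|
\le k^{2/3}.
\end{equation}
We assume that \eqref{azuma} holds for the polynomially many sequences used
below. The rest of the proof is deterministic. Fix $n$ with $\tau_n<\zeta$. Only
steps of index less than $n$ are counted, and $O$ is the set of net points in
$B(0,15M)$ which are saturated at index $n$.

\subsection{The capacity of the saturated set}
\begin{lemma}\label{lem-cap}
If $|O|\ge J$, then at least $ckM^2\sqrt J$ regular steps start in $B(0,M/2)$.
\end{lemma}
\begin{proof}
Let $\phi$ be $1$-Lipschitz, with $\ind_{B(0,4)}\le\phi\le\ind_{B(0,5)}$. Define
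\[
v(y)=\sum_{j\le n}\phi(Z_j-y),\qquad
v^*(y)=\sum_{j<n,\ j\text{ regular}}\phi(Z_j-y),\qquad w=\min(v,k).
\]
Apply \eqref{azuma} to $\phi(\cdot-y)$, for $y$ in a grid of mesh $k^{-2}$. This
gives $v\ge\Pi v^*-2k^{2/3}$ on $B(0,17M)$.

We claim that $v^*(y)\ge w(y)-1$ if $y\in B(0,17M)$ is at distance more than $1$
from $\kD$. Let $x\notin\kD$ be a net point within distance $1$ of $y$. If $x$ is
not saturated at index $n-1$, then all steps started in $B(y,5)$ are regular, so
$v^*(y)\ge v(y)-1$. Otherwise, the first $\lfloor k\rfloor$ steps started in
$B(x,2)$ are regular, so $v^*(y)\ge k-1$. This proves the claim.

Since also $\Pi w\le k$, we obtain that $w$ is almost superharmonic:
\begin{equation}\label{super}
w(y)\ge\Pi w(y)-3k^{2/3}\qquad
\text{if }y\in B(0,16M)\text{ and }\operatorname{dist}(y,\kD)>2.
\end{equation}
Moreover $w=k$ within distance $2$ of $O$. Run the walk with kernel $\Pi$ from
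$y\in B(0,M/4)$. Let $h(y)$ be the probability that it comes within distance $2$
of $O$ before leaving $B(0,16M)$. Its mean exit time is at most $CM^2$, and the
function $\min(1,|\cdot|^{2-d})$ is superharmonic. So optional stopping in
\eqref{super} gives
\begin{equation}\label{stopping}
w(y)\ge k\Big(h(y)-C\sum_{x\in\kD}\min(1,|y-x|^{2-d})\Big)-Ck^{2/3}M^2.
\end{equation}

We bound $h$ through the capacity of $O$. Let $G$ be the Green function of
$B(0,16M)$, normalized by $G(y,x)\sim|y-x|^{2-d}$ as $y\to x$. Extend it to
$y\in B(0,16M+1)$ by the reflection formula, and let
$\psi=\sum_{x\in O}\min(1,G(\cdot,x))$. Then $\Pi\psi=\psi$ at all points of
$B(0,16M)$ at distance more than $2$ from $O$, and $\psi\le0$ outside $B(0,16M)$.
Furthermore $\psi\le C|O|^{2/d}$ everywhere, and $\psi\ge c|O|M^{2-d}$ on
$B(0,M/4)$. Hence
\[
h(y)\ge c|O|^{1-2/d}M^{2-d}\ge c\sqrt J\,M^{2-d}.
\]
Integrating \eqref{stopping}, and using the claim, we get
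\[
\int_{B(0,M/4)}v^*\ge kM^2(c\sqrt J-C\log r)-Ck^{2/3}M^{d+2}\ge ckM^2\sqrt J.
\]
The lemma follows, since each regular step contributes at most $C$ to the
integral.
\end{proof}

\subsection{Change of scale}
Assume now that $|O|\le2J$. An irregular step started in $B(0,14.5M)$ starts
within distance $1$ of $O\cup\kD$, since the nearest net point is not active.
Consider the maximal runs of consecutive irregular steps which meet
$B(0,14M+2)$. Each has diameter at most $CJ$. Unless it begins at index $0$, it
follows a regular step started within distance $3$ of $O\cup\kD$. So by
\eqref{few}, there are at most $CJk$ such runs. Sum the increments of $f(Z_j)$,
and use \eqref{azuma} for the regular steps. For $f$ supported in $B(0,14M)$, we
obtain
\begin{equation}\label{balance}
\Big|\sum_{j\text{ regular}}(\Pi f-f)(Z_j)\Big|
\le2\|f\|_\infty+CJ^2k\|\nabla f\|_\infty.
\end{equation}

We also need to compare $r$-steps with larger ones. Let $m$ be either $M$ or
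$\rho/r$. In both cases $m\ge M^{1/3}$, which is much larger than $J^2$. Let $D$
be a ball whose $(m+3)$-neighborhood lies in $B(0,14M)$. Let $N$ be the number of
$mr$-steps started in $D$ by time $\tau_n$, and $N^*$ the number of regular
$r$-steps started during these $mr$-steps. Then
\begin{equation}\label{convert}
N^*=(1+o(1))\,m^2N+O(m^2+mJ^2k).
\end{equation}
To see this, let $y_j$ be the starting point of the $mr$-step in progress at time
$\tau_j$, and take $f_j=|\cdot-y_j|^2\ind_{\{y_j\in D\}}$. This function is
$3m$-Lipschitz on $B(Z_j,2)$, and $\Pi f_j-f_j=\ind_{\{y_j\in D\}}$. Consider the
sum of the increments $f_j(Z_{j+1})-f_j(Z_j)$. Each completed $mr$-step started
in $D$ contributes $m^2+O(m)$, and the unfinished one contributes $O(m^2)$. On
the other hand, the regular indices contribute $N^*+O(mk^{2/3})$, by
\eqref{azuma}. The irregular ones form at most $CJk+N$ pieces of runs, each
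contributing $O(mJ)$. This proves \eqref{convert}.

\begin{proof}[Proof of Proposition~\ref{prop-load}]
Apply \eqref{convert} with $m=M$ and $D=B(0,2M)$. Since $\tau_n<\zeta$, we have
$N\le2R^\theta=2kM^\theta$. Thus, if $|O|\le2J$,
\begin{equation}\label{center}
\text{at most $CkM^{2+\theta}$ regular steps start in $B(0,M/2)$.}
\end{equation}
As $M^\theta=o(\sqrt J)$, Lemma~\ref{lem-cap} excludes $J\le|O|\le2J$. But $|O|$
grows by at most $C$ at each step. Hence $|O|<J$ for all $n$ with $\tau_n<\zeta$,
and \eqref{balance}, \eqref{convert} and \eqref{center} hold for all these $n$.

Let $F$ be a $C^2$ function equal to $(|x|^{2-d}-14^{2-d})_+^3$ for $|x|\ge1/3$.
Outside $B(0,1/3)$ we have $\Delta F\ge0$, and $\Delta F\ge c$ on
$B(0,13.5)\setminus B(0,1/3)$. Using \eqref{balance} with $f=F(\cdot/M)$, and
\eqref{center}, we find that at most $CkM^{2+\theta}$ regular steps start in
$B(0,13M)$.

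Finally, let $m=\rho/r$, so that $m\le2M^{2/3}$, and let $x\in B(0,12M+m)$ belong
to $(m/d)\Z^d$. Take
\[
f(y)=\big(1+|y-x|^2/m^2\big)^{-\frac{d-2}2}\,\chi\big((y-x)/M\big),
\]
where $\chi$ is smooth, equal to $1$ on $B(0,1/4)$ and to $0$ outside $B(0,1/2)$.
Then $-\Delta f\ge cm^{-2}$ on $B(x,6m)$, $-\Delta f\ge0$ on $B(x,M/4)$, and
$|\Delta f|\le C(m/M)^{d-2}M^{-2}$ elsewhere. By \eqref{balance}, the number of
regular steps started in $B(x,5m)$ is at most
\[
Cm^2\Big((m/M)^{d-2}kM^\theta+1+J^2k/m\Big)=o(m^2k).
\]
By \eqref{convert} with $D=B(x,3m)$, only $o(k)$ of the $\rho$-steps start in
$B(x,3m)$ by time $\tau_n$. At most one more starts before $\tau_{n+1}$. Every
ball of radius $2m$ centered in $B(0,12M)$ lies in such a $B(x,3m)$, and
$k\le\rho^\theta$. This concludes the proof.
\end{proof}

\section{Slicing of a trajectory}\label{sec-slice}
\subsection{From steps to time}
Call a time interval \emph{admissible} if it is contained in $[0,\zeta)$ and the
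walk stays in $B(z,8R)$ during it.

\begin{proposition}\label{prop-reg}
W.o.p., the following statements hold.
\begin{enumerate}
\item[(i)] An admissible interval of length $u$ has diameter at most $Q\sqrt u$.
\item[(ii)] For all $x\in\R^d$ and $L\ge1$, the time spent in
$B(x,L)\cap B(z,8R)$ before $\zeta$ is at most $QL^2$.
\item[(iii)] For each dyadic $t\in[T^{1/3},T^{1-a/2}]$, an admissible interval of
length at most $t^{1+\kappa}$ contains at most $Q^9$ $t$-windows which are not
good.
\end{enumerate}
\end{proposition}
\begin{proof}
We work on the event of Proposition~\ref{prop-load}. Let
$r\in[R^\eps,R^{1-\alpha}]$ be an integer. Suppose that an $r$-step or a
$t(r)$-window is started in $B(z,11R)$ before $\zeta$, and is not good. Then the
net point nearest to its starting point is $r$-defective. By
Lemma~\ref{lem-defect}, we may assume that
\begin{equation}\label{sparse-defect}
\text{any ball of radius $r^{1+2\kappa}$ contains at most $C\log r$ defective net
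points of $B(z,12R)$.}
\end{equation}

\emph{Stretches of steps.} We claim that w.o.p., any $n\le r^\gamma$ consecutive
$r$-steps, performed in $B(z,11R)$ before $\zeta$, form an interval whose diameter
satisfies
\begin{equation}\label{stretch}
r^{1-2\theta}\sqrt n\ \le\ \text{diameter}\ \le\ r^{1+2\theta}\sqrt n.
\end{equation}
There are polynomially many possible first steps, so we may fix one. By
\eqref{sparse-defect} and the bound on the load, at most $Cr^\theta\log r$ of the
$n$ steps are not good. Let $Z_0=0,Z_1,\dots,Z_n$ be the positions, in units of
$r$. A good step has conditional mean $O(r^{-\gamma})$, so Azuma's inequality
gives the upper bound. For the lower bound, write
\[
n\le\sum_{j<n}|Z_{j+1}-Z_j|^2=|Z_n|^2-2\sum_{j<n}Z_j\cdot(Z_{j+1}-Z_j).
\]
By Azuma's inequality again, w.o.p.\ for each integer $D\le2n$, the right side is
at most $D^2+CD\sqrt n\,r^\theta\log R$ whenever $\max_j|Z_j|\le D$. This proves
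\eqref{stretch}.

\emph{Local times.} Let $\rho=\lceil R^{2\eps}\rceil$ and
$r=\lfloor\rho^{1-\gamma/4}\rfloor$. A ball of radius $\rho$ centered in
$B(z,10R)$ is met by at most $\rho^\theta+1$ $\rho$-steps before $\zeta$. By
\eqref{stretch}, each of them is covered by $Cr^{4\theta}(\rho/r)^2$ balls of
radius $r+1$. So the visited fraction of the ball is at most
$C\rho^{5\theta}(r/\rho)^{d-2}<1$. By Lemma~\ref{lem-energy}, w.o.p.\ all local
times in $B(z,9R)$ are at most $R^{C\eps}$ before $\zeta$.

\emph{Proof of (i) and (ii).} Consider the intervals contained in $[0,\zeta)$ and
spent in $B(z,9R)$. Let $T^+(\rho)$ be the largest length of such an interval
with diameter at most $\rho$. Let $T^-(\rho)$ be the smallest length of one with
diameter at least $\rho$. For $1\le\rho\le R^{2\eps}$, we have
$T^-(\rho)\ge1$, and $T^+(\rho)\le R^{C\eps}$ by the bound on local times. For
$R^{2\eps}<\rho\le20R$, let $r=\lfloor\rho^{1-\gamma/4}\rfloor$, and count the
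complete $r$-steps in the interval. By \eqref{stretch},
\[
T^+(\rho)\le Cr^{4\theta}(\rho/r)^2\,T^+(2r),\qquad
T^-(\rho)\ge cr^{-4\theta}(\rho/r)^2\,T^-(r).
\]
Iterating a bounded number of times, we lose in total a factor
$R^{C\eps+C\theta/\gamma}\le\sqrt Q$. So $T^+(\rho)\le\sqrt Q\,\rho^2$ and
$T^-(\rho)\ge\rho^2/\sqrt Q$. The second bound gives (i).

For (ii), suppose first that $L\le R^{1-\alpha}/4$, and let
$r=\lceil\max(2L,R^\eps)\rceil$. The time to be bounded is spent during at most
$r^\theta$ $r$-steps, each lasting at most $T^+(2r)+1$. This gives
$CR^{\theta+2\eps}\sqrt Q\,L^2$. For larger $L$, cover $B(z,8R)$ by
$CR^{d\alpha}$ balls of radius $R^{1-\alpha}/4$.

\emph{Proof of (iii).} Write $t=t(r)$, with $R^{1/4}\le r\le R^{1-\alpha}$. By
(i), the interval has diameter at most $r^{1+2\kappa}$. So by
\eqref{sparse-defect}, its windows which are not good start within distance $r$
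of one of $C\log r$ points. By (i) and (ii), each of these points accounts for at
most $Q(2Qr)^2/t\le Q^8$ windows.
\end{proof}

\begin{corollary}\label{cor-stay}
On the event of Proposition~\ref{prop-reg}, if $X_s\in B(z,6R)$ and
$N_R(z,s)\le R^\theta$, then $[s,s+2T]$ is admissible and has diameter at most
$R/3$.
\end{corollary}
\begin{proof}
As long as the diameter of $[s,u]$ is less than $R$, the load grows by at most
one, so $[s,u]$ is admissible. If $u\le s+2T$, then (i) bounds its diameter by
$Q\sqrt{2T}\le R/3$.
\end{proof}

In particular, with $z=0$ and $s=0$, these results apply on $[0,2T]$ to the walk
\eqref{rule}, and thus to any fresh copy driven by i.i.d.\ noise.

\subsection{Comparison with independent strands}
For dyadic $t\in[T^{1/3},T^{1-a/2}]$, define
\[
\xi_j=Y^{jt}_t\,\ind_{\{|Y^{jt}_t|\le2Q\sqrt t\}},\qquad
S^t_u=\sum_{j:\,(j+1)t\le u}\xi_j.
\]

\begin{lemma}\label{lem-slice}
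(a) On the event of Proposition~\ref{prop-reg}, for each admissible interval
$[u,v]$ with $v-u\le t^{1+\kappa}$,
\[
|(X_v-X_u)-(S^t_v-S^t_u)|\le Q^{11}\sqrt t.
\]
(b) Let $s$ be a stopping time after which the noise is i.i.d.\ uniform and
independent of $\kF_s$. There is a Brownian motion $W$, independent of $\kF_s$,
such that w.o.p.\ $|S^t_{s+u}-S^t_s-\sigma_tW_u|\le Q^2\sqrt t$ for all
$u\le R^3$.
\end{lemma}
\begin{proof}
In a good window, (W1) and (i) show that the truncation has no effect, and that
the error is at most $t^{2/5}$. There are at most $t^\kappa$ such windows. By
(iii), there are at most $Q^9+2$ other windows, including the incomplete ones at
both ends. Each gives an error of at most $3Q\sqrt t$. This proves (a).

The $\xi_j$ with $jt\ge s$ are i.i.d., centered, and have scalar covariance. By
Corollary~\ref{cor-stay}, w.o.p.\ $\xi_j=Y^{jt}_t$. So this covariance differs
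from $t\sigma_t^2I$ by less than any power of $1/R$. Now (b) follows from
\eqref{IH} and \eqref{KMT}, with $x=(\log R)^2$.
\end{proof}

We shall study the walk after a stopping time $s$ with $X_s\in B(z,6R)$. We may
modify it from the first time after $s$ at which it leaves $B(z,20R)$, so that it
keeps following \eqref{update} with fresh noise. It remains a $B(z,20R)$-walk,
and (b) applies. Nothing changes before this exit time, so we always assume that
this has been done.

\section{Loss of memory}\label{sec-memory}
Let $s$ be a stopping time with values in $T\N\cup\{\infty\}$. Assume that
$X_s\in B(z,6R)$ and $N_R(z,s)\le R^\theta$ whenever $s<\infty$. All events in
this section are intersected with $\{s<\infty\}$.

\begin{proposition}\label{prop-memory}
The probability that the window $[s,s+T]$ is not good is at most $R^{-1/6}$.
\end{proposition}

Let $X'_n=Y^s_{n-s}$ for $n\ge s$. From now on, disagreements are between $X$ and
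$X'$. The results of Section~\ref{sec-slice} apply to both walks on $[s,s+2T]$,
with the same fresh copies and the same increments $\xi_j$. Let $\lambda$ be the
largest dyadic number not exceeding $T^a$. We take $\eta$ so small that all the
powers $Q^C$ below are at most $\lambda^{1/10}/4$.

\subsection{Free intervals}
Fix a dyadic $t\in[\sqrt T,T]$, and set
\[
t'=t/\lambda,\qquad g=t/\lambda^4,\qquad t_0=t/\lambda^{2K+2},\qquad
\delta=\sqrt t/\lambda^K,\qquad S=S^{t_0}.
\]
Both $t'$ and $t_0$ lie in $[T^{1/3},T^{1-a/2}]$, and $t\le t_0^{1+\kappa}$. By
Lemma~\ref{lem-slice}(a), w.o.p., over any interval of length at most $t$ in
$[s,s+2T]$,
\begin{equation}\label{follow}
\text{the increments of $X$ and of $X'$ are within $\delta/2$ of that of $S$.}
\end{equation}

Let $u\in[s,s+T]$ be a multiple of $t'$, and let $I=[u,u+t]$. For a multiple $p$
of $g$ in $[u+g,u+t]$, a \emph{return after $p$} is a pair $v\in[u,p-g]$,
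$v'\in[p,u+t]$, with $|S_{v'}-S_v|\le\delta$. We call $I$ \emph{free} if for all
these $p$,
\[
\pp[\text{there is a return after }p\mid\kF_p]\le1/2.
\]
This property depends only on the noise in $I$. Moreover
\begin{equation}\label{notfree}
\pp[I\text{ is not free}\mid\kF_u]\le1/\lambda.
\end{equation}
Indeed, for fixed $p$, the past and the future of $S$ seen from $S_p$ are
independent walks with the same symmetric steps. As in
Lemma~\ref{lem-slice}(b), w.o.p.\ they are within $\delta$ of two independent
Brownian motions, multiplied by $\sigma_{t_0}$. By scaling and
Lemma~\ref{lem-miss}, the condition at $p$ fails with probability at most
$2\lambda^{-6}$. There are at most $\lambda^4$ values of $p$.

\begin{lemma}\label{lem-one}
W.o.p., for all $t$ and $u$ as above, if $I$ is free then at most $Q^C$ of the
$t'$-windows in $I$ contain a disagreement.
\end{lemma}
\begin{proof}
We may fix $t$ and $u-s$.

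\emph{Meetings with the distant past.} Call a $t'$-window in $I$ \emph{forced}
if, during it, one of the two walks is adjacent to a site which this walk visited
by time $u$. We show that w.o.p.\ the number $F$ of forced windows is at most
$Q^C$. We argue for $X$, and the same argument applies to $X'$.

Let $A$ be the set of sites of $B(X_u,R/2)$ visited by time $u$. By (i) of
Proposition~\ref{prop-reg}, no other old site can be approached during $I$, and
each earlier $t'$-window which meets $A$ has diameter at most $Q\sqrt{t'}$. So by
(ii), for all $y\in\R^d$ and $L\ge\sqrt{t'}$,
\begin{equation}\label{cover}
A\cap B(y,L)\text{ is covered by $Q^CL^2/t'$ balls of radius $Q\sqrt{t'}$.}
\end{equation}
This property is $\kF_u$-measurable. Let $A'$ be the $4Q\sqrt{t'}$-neighborhood
of $A$, and let $W$ be the Brownian motion of Lemma~\ref{lem-slice}(b) for $S$ at
time $u$. If the window starting at $u+it'$ is forced by $X$, then \eqref{follow}
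gives $X_u+\sigma_{t_0}W_{it'}\in A'$.

We now bound the Green potential of $A'$. By \eqref{cover}, the volume of
$A'\cap B(y,Q\sqrt{it'})$ is at most $Q^Ci\,(t')^{d/2}$ for $i\ge1$. Since
$d\ge4$,
\[
\sup_y\sum_{i=0}^{\lambda}\pp[y+\sigma_{t_0}W_{it'}\in A'\mid\kF_u]
\le2+Q^C\sum_{i=1}^{\lambda}i^{1-d/2}\le Q^C.
\]
By the Markov property, the number of $i\le\lambda$ with
$X_u+\sigma_{t_0}W_{it'}\in A'$ has an exponential tail on the scale $Q^C$. The
bound on $F$ follows.

\emph{Trials.} Call $p\in g\N$ an \emph{opportunity} if $[p-g,p]\subset I$
contains no disagreement. Let $p_1$ be the first opportunity. Given $p_i$, let
$q_i$ be the right end of the $t'$-window containing the first disagreement in
$I$ after $p_i$. Let $p_{i+1}$ be the first opportunity with $p_{i+1}\ge q_i+g$.
These are stopping times, which may be infinite. Let $n$ be the number of finite
$q_i$.

Suppose that a $t'$-window is good for both $X$ and $X'$. Since
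$g\le(t')^{1-2a}$, condition (W2) provides a $g$-window in it on which both walks
agree with the same fresh copy. Its right end is an opportunity. Consequently,
consider the $t'$-windows between $q_i$ and $p_{i+1}$, or between $u$ and $p_1$.
All of them, except the one containing the next opportunity, fail to be good for
one of the two walks. By (iii) of Proposition~\ref{prop-reg}, the number of
$t'$-windows containing a disagreement is thus at most
\begin{equation}\label{count}
2n+1+2Q^9.
\end{equation}

It remains to bound $n$. Let the first disagreement after $p_i$ be the step from
time $m$ to time $m+1$. The two walks use the same noise, so they see different
local times around them at time $m$. But their paths on $[p_i-g,m]$ are
translates of each other. So at time $m$, one of them is adjacent to a site which
it visited at some time $v<p_i-g$. If $v\le u$, then the window ending at $q_i$
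is forced. If $v>u$, then by \eqref{follow} the pair $(v,m)$ is a return after
$p_i$.

Let $E_i$ be the event that $p_i<\infty$, that the conditional probability given
$\kF_{p_i}$ of a return after $p_i$ is at most $1/2$, and that there is such a
return with $v'\le q_i$. This event is determined by time $p_{i+1}$, and has
conditional probability at most $1/2$ given $\kF_{p_i}$. So w.o.p., for every
$j\ge(\log R)^2$, at most $3j/4$ of the events $E_1,\dots,E_j$ occur. If $I$ is
free, then for each $i\le n$, either $E_i$ occurs or the window ending at $q_i$
is forced. These windows are distinct. Hence $n\le\max((\log R)^2,4F)$, and
\eqref{count} concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-memory}}
For $j\ge0$, let $D_j$ be the number of $(T/\lambda^j)$-windows in $[s,s+T]$
which contain a disagreement.

We first check (W2). The $\lambda$ windows of length $T/\lambda$ use independent
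noise. By \eqref{notfree}, w.o.p.\ at most $\lambda/10$ of them are not free.
Lemma~\ref{lem-one} then gives $D_2\le\lambda Q^C+\lambda^2/10\le\lambda^2/3$.
Since $T/\lambda^2\ge T^{1-2a}$, condition (W2) holds w.o.p.

We turn to (W1). Let $j^*$ be the largest integer with $\lambda^{j^*}\le\sqrt T$.
Fix $j<j^*$ and $t=T/\lambda^j$. Consider a $t$-window which contains a
disagreement, and let $u$ be the right end of its first $t'$-window with a
disagreement. Then $u$ is a stopping time, so \eqref{notfree} applies to
$[u,u+t]$. By Lemma~\ref{lem-one}, the number of $t'$-windows with a disagreement
in our $t$-window is at most $1+Q^C$ if $[u,u+t]$ is free. It is always at most
$\lambda$. Summing over the $t$-windows, we obtain
\[
\E[D_{j+1}]\le(2+Q^C)\,\E[D_j]+o(1).
\]
As $D_0\le1$, this gives $\E[D_{j^*}]\le\lambda^{j^*/10}\le T^{1/20}$. Thus
$D_{j^*}\le T^{0.14}$, except with probability $T^{-0.09}$.

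The windows of level $j^*$ have length at most $T^{1/2+a}$. The difference
$X-X'$ is constant on those without disagreement. On each of the others it moves
by at most $2Q\,T^{1/4+a/2}$, by (i) of Proposition~\ref{prop-reg}. So its total
displacement is at most $2Q\,T^{0.39+a/2}\le T^{2/5}$, which is (W1). Finally
$T^{-0.09}=o(R^{-1/6})$. \qed

\section{Proof of the theorems}\label{sec-proof}
\subsection{The induction step}
\begin{proposition}\label{prop-step}
There is $R_0$, independent of $\beta$, such that if $R\ge R_0$ and \eqref{IH}
holds, then $\HH(R)$ holds and $|\sigma_T-\sigma_{T/2}|\le T^{-\kappa/8}$.
Moreover, let $t$ be the dyadic number in $[T^{1-\kappa/2},2T^{1-\kappa/2})$.
Then the walk \eqref{rule} can be coupled with $W$ so that w.o.p.
\begin{equation}\label{strong}
\max_{u\le T}|X_u-\sigma_tW_u|\le T^{1/2-\kappa/7}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\Delta=R^{1-\kappa/3}$. We have $t^{1+\kappa}\ge R^{2+\kappa/2}$ and
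$Q^{12}\sqrt t\le\Delta\le T^{1/2-\kappa/7}$. So \eqref{strong} follows from
Corollary~\ref{cor-stay} and Lemma~\ref{lem-slice}. Since $|X_u|\le u$, it implies
that $\sigma_T$ and $\sigma_{T/2}$ are both within $CT^{-\kappa/7}$ of
$\sigma_t$.

To prove $\HH(R)$, consider a $B(z,20R)$-walk. Call a $T$-window or an $R$-step
\emph{relevant} if it starts in $B(z,6R)$, at a time when the load of $z$ is at
most $R^\theta$. By Corollary~\ref{cor-stay} and (ii) of
Proposition~\ref{prop-reg}, w.o.p.\ there are at most $Q(7R)^2/T\le Q^6$ relevant
windows, and at most $R^3$ relevant steps. The $j$-th relevant window starts at a
stopping time. So by Proposition~\ref{prop-memory}, all relevant windows are good,
except with probability $2Q^6R^{-1/6}=o(R^{-1/10})$.

It remains to show that the $j$-th relevant step $[s,s']$ is good w.o.p. The load
does not change before its end, so the step is admissible. By (ii), its length is
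at most $CQR^2\le t^{1+\kappa}$. By Lemma~\ref{lem-slice}, there is a Brownian
motion $W$ independent of $\kF_s$ such that w.o.p.
\begin{equation}\label{exit}
|X_{s+u}-X_s-\sigma_tW_u|\le\Delta\qquad\text{for all }u\le s'-s.
\end{equation}
By Markov's inequality, w.o.p.\ the conditional probability given $\kF_s$ that
\eqref{exit} fails is at most $1/R$.

Let $\tau^\pm$ be the exit times of $\sigma_tW$ from $B(0,R\pm2\Delta)$. On
\eqref{exit}, we have $\tau^-\le s'-s\le\tau^+$. Compare the larger ball with a
tangent half-space. The gambler's ruin estimate shows that $\sigma_tW$ moves by at
most $\sqrt{R\Delta}$ during $[\tau^-,\tau^+]$, except with probability
$C\sqrt{\Delta/R}$. Moreover $\sigma_tW_{\tau^-}$ is uniform on its sphere. So the
conditional law of $(X_{s'}-X_s)/R$ integrates $1$-Lipschitz functions like the
uniform law, up to an error $C\sqrt{\Delta/R}=CR^{-\kappa/6}\le R^{-\gamma}/2$.
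Hence the step is good.
\end{proof}

\subsection{The initial scales}\label{sec-base}
\begin{lemma}\label{lem-base}
For each large enough $R$, the property $\HH(R)$ holds for all $\beta$ small
enough, depending on $R$.
\end{lemma}
\begin{proof}
Let $\Lambda=B(z,20R)$ and $N=R^7$. Start a simple random walk at any site of
$\Lambda$. With probability at least $c/R$, it hits $B(z,R/2)$ and then leaves
$B(z,4R)$, within $R^4$ steps and without leaving $\Lambda$; see
\cite[Proposition 1.5.10]{L}. Each such excursion accounts for a new unit of the
load $N_R(z,\cdot)$.

Consider a $\Lambda$-walk. While its local times in $\Lambda$ are at most $2N$,
any prescribed step inside $\Lambda$ has probability at least
$e^{-2\beta N}/(2d)$. So for small $\beta$, the same excursion has conditional
probability at least $c/R$. In its first $N$ units of time in $\Lambda$, the walk
makes at least $R^3/2$ successive attempts. Thus, with probability at least
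$1-1/R$, the load exceeds $R^\theta$ before the time spent in $\Lambda$ exceeds
$N$.

On this event there are at most $N$ relevant windows, and every relevant window
or step starts with local times at most $N$ in $\Lambda$. From such a
configuration, the dynamics converges to simple random walk as $\beta\to0$,
uniformly. For simple random walk, a window contains no disagreement with its
fresh copy unless it leaves $\Lambda$, which has probability at most
$C\exp(-cR^{4\eta})$. Also, its exit law is within $R^{-\gamma}/2$ of the uniform
law, by \eqref{KMT} and the last paragraph of the previous proof. Hence for
small $\beta$, the point $z$ is defective with probability at most $2/R$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{theo-clt}]
Choose $R_*\ge R_0$ so large that Lemma~\ref{lem-base} applies to all integers
above $R_*^{\eps/2}$, and that the sum of $T^{-\kappa/8}$ over dyadic
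$T\ge t(R_*)$ is at most $1/(4\sqrt d)$. Then choose $\beta_0$ such that for
$\beta\le\beta_0$, the property $\HH(r)$ holds for all
$r\in[R_*^{\eps/2},R_*]$, and $|\sqrt d\,\sigma_t-1|\le1/4$ for all dyadic
$t\le t(R_*)$. By induction on $R$, Proposition~\ref{prop-step} shows that
\eqref{IH} holds for every $R>R_*$.

It follows that $\sigma_t$ converges along dyadic $t$ to some $\sigma>0$, with
$|\sigma_t-\sigma|\le Ct^{-\kappa/8}$. Given a large $n$, choose $R$ with
$n\le t(R)<2n$. Replacing $\sigma_t$ by $\sigma$ in \eqref{strong} gives
\eqref{main}. Finally, $\sigma_t^2\to1/d$ as $\beta\to0$ for each fixed $t$, and
the bound on $|\sigma_t-\sigma|$ is uniform in $\beta$. Hence
$\sigma(\beta)^2\to1/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo-trans}]
The estimate on $\E[|X_n|^2]$ follows from \eqref{main} and $|X_n|\le n$. Let
$0<b<c$. Brownian motion visits $B(0,Cn^{1/2-b})$ after time $n/2$ with
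probability $O(n^{-b(d-2)})$. So by \eqref{main},
\[
\pp\Big[\min_{n/2\le m\le n}|X_m|\le n^{1/2-b}\Big]
+\pp\Big[\max_{m\le n}|X_m|\ge n^{1/2+b}\Big]=O(n^{-b(d-2)}).
\]
This is summable over dyadic $n$, and the Borel--Cantelli lemma concludes the
proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-fold}]
Choose $R$ with $n\le t(R)<2n$, so that $Q\le n^{1/100}$. Apply
Corollary~\ref{cor-stay} and (ii) of Proposition~\ref{prop-reg}, with $z=0$.
\end{proof}

\end{document}
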